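\documentclass[12pt,a4paper]{article}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ga}{G_{\mathrm{ad}}}
\newcommand{\Ea}{E_{\mathrm{ad}}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}

\title{The commensurated subgroups and locally compact completions of Chevalley groups over commutative rings}
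\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a Chevalley group of rank at least $2$ and $R$ a commutative ring in which the structure constants of $G$ are invertible. We show that every subgroup of $G(R)$ commensurated by the elementary subgroup $E(R)$ has a subgroup $H_0$ of finite index such that $E(A)\leq H_0\leq C(A)$, where $A$ is an ``almost ideal'' of $R$. We deduce this from a description of all homomorphisms with dense image from $E(R)$ to arbitrary locally compact groups: modulo the centre, each of them is induced by a homomorphism from $R$ to a locally compact ring.
\end{abstract}

\section{Introduction}
Two subgroups of a group are \textit{commensurable} if their intersection has finite index in both. A subgroup $H$ is \textit{commensurated} by a subgroup $\Gamma$ if all $\Gamma$-conjugates of $H$ are commensurable with $H$. For example, $\SL_n(\Z[1/p])$ commensurates $\SL_n(\Z)$.

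Let $G$ be a Chevalley--Demazure group scheme with an irreducible root system of rank at least $2$, and let $R$ be a commutative ring. Assume that $2\in R^\times$ in types $B_l,C_l,F_4$ and that $6\in R^\times$ in type $G_2$. In 1986, extending theorems of J. Wilson \cite{wilson} and I. Golubchik \cite{golubchik} on $\GL_n$, L. Vaserstein \cite{vas} showed that each subgroup $H\leq G(R)$ normalised by the elementary subgroup $E(R)$ satisfies
\begin{equation}\label{e1}
E(R,I)\leq H\leq C(I)
\end{equation}
for a unique ideal $I$. Here $E(R,I)$ is the relative elementary subgroup and $C(I)$ the full congruence subgroup of level $I$.

How far can normality be weakened before such a description is lost? One possibility is to pass to subnormal subgroups. These were described for $\GL_n$ by Wilson \cite{wilson}, Vaserstein \cite{vassub} and N. Vavilov \cite{vavilov}, and in 2020 by R. Preusser \cite{preusser} for the odd-dimensional unitary groups, which include the classical Chevalley groups.

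Another possibility is to pass to commensurated subgroups. In the late 1970s G. Margulis and R. Zimmer conjectured that an infinite commensurated subgroup of an $S$-arithmetic group of higher rank is $S'$-arithmetic for some $S'\subseteq S$. The first cases were settled by T. Venkataramana \cite{venky}. In 2013, Y. Shalom and G. Willis \cite{sw} proved the conjecture for Chevalley groups over number fields. They also showed that the conjecture, the normal subgroup theorem, the congruence subgroup problem and superrigidity are aspects of a single problem, that of describing homomorphisms to locally compact groups. In 2026, Shalom, Venkataramana and Willis \cite{svw} settled the conjecture for nonuniform arithmetic groups over number fields and treated certain Chevalley groups over global function fields. All these results concern subrings of global fields.

Here we solve both problems for Chevalley groups over all rings $R$ as above, with no finiteness or arithmetic assumption. Call an additive subgroup $A\subseteq R$ an \textit{almost ideal} if $AA\subseteq A$ and $\{a\in A\mid ra\in A\}$ has finite index in $A$ for each $r\in R$. An example is $I\cap\pi^{-1}(\Z_p)$, where $I$ is an ideal and $\pi:R\to\Q_p$ a ring homomorphism. We prove that if $H\leq G(R)$ is commensurated by $E(R)$, then
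\begin{equation}\label{e2}
E(A)\leq H_0\leq C(A)
\end{equation}
for an almost ideal $A$ and a subgroup $H_0$ of finite index in $H$. Theorem \ref{thmB} gives the precise necessary and sufficient condition. It is derived from Theorem \ref{thmA}, which says that if $E(R)\to\LL$ is a homomorphism with dense image to any locally compact group, then there are a locally compact ring $\hat R$ and a homomorphism $R\to\hat R$ with dense image such that
\begin{equation}\label{e3}
\Ea(\hat R)\leq \LL/Z(\LL)\leq \Ga(\hat R).
\end{equation}
The subscript refers to the adjoint group, and the second inclusion is a continuous injection compatible with the maps from $E(R)$.

For discrete $\LL$, \eqref{e3} amounts to \eqref{e1} for normal subgroups of $E(R)$. For profinite $\LL$ it gives the centrality of the congruence kernel, proved over Noetherian rings in \cite{rr}. For Lie groups it is a rigidity theorem in the spirit of \cite{bt,rap}. As far as we know, \eqref{e2} and \eqref{e3} are new even for $\SL_n(\Z[t])$.

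The proof uses \eqref{e1}, together with A. Stepanov's generic element method \cite{stepuni}. If there are two root lengths, we follow his use of identities with constants in \cite{stepdl}. This approach is not available in the simply laced case (cf. \cite{stepfree}), which is the main one. There we use local compactness to show that the entries of elements of $H$ satisfy integral equations, and this reduces the problem to rings that are finitely generated as abelian groups.

Section 2 fixes notation and Section 3 collects facts about Chevalley groups. In Section 4 we compare the lower and upper level of a subgroup containing the elementary group over the base ring. Section 5 constructs $\hat R$. The key continuity statement is proved in Section 6 for types $A_l,D_l,E_l$ and in Section 7 for the other types. Section 8 contains the main results, Theorems \ref{thmA} and \ref{thmB}, and some consequences.

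\section{Notation}
For elements $\sigma,\tau$ of a group we write ${}^\tau\sigma:=\tau\sigma\tau^{-1}$ and $[\sigma,\tau]:=\sigma\tau\sigma^{-1}\tau^{-1}$. Rings and algebras are commutative with $1$, and subalgebras contain $1$. A \textit{nonunital subring} is an additive subgroup closed under multiplication; it may or may not contain $1$. The elementary transvections in $\SL_n$ are denoted by $t_{ij}(r)$. Locally compact groups and rings are Hausdorff, $\LL^0$ is the identity component of $\LL$, and a Lie group may have any number of components.

Throughout, $\Phi$ is a reduced irreducible root system of rank $l\geq2$. If $\Phi$ is simply laced, all roots are called long. We set
\[K:=\Z\ \text{ for }A_l,D_l,E_l,\qquad K:=\Z[\tfrac12]\ \text{ for }B_l,C_l,F_4,\qquad K:=\Z[\tfrac16]\ \text{ for }G_2,\]
and $R$ denotes a $K$-algebra.

\section{Chevalley groups}
Let $G$ be a Chevalley--Demazure group scheme of type $\Phi$ over $K$, with root elements $x_\alpha(r)$. We describe its adjoint representation, its elementary and congruence subgroups, and the parabolic subgroup of a long root.

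\subsection{The adjoint representation}
Let $\g$ be the Lie algebra over $K$ with Chevalley basis consisting of the $e_\alpha$ $(\alpha\in\Phi)$ and the coroots $h_\alpha=[e_\alpha,e_{-\alpha}]$ of the simple roots. Put $\g(R):=\g\otimes_KR$. If $\alpha+\beta\in\Phi$, then $[e_\alpha,e_\beta]=c_{\alpha\beta}e_{\alpha+\beta}$ with $c_{\alpha\beta}\in K^\times$. Let $\kappa$ be the invariant symmetric form with $\kappa(e_\alpha,e_{-\alpha})=1$ for long $\alpha$. Then $\kappa(e_\alpha,e_{-\alpha})\in K^\times$ for all $\alpha$.

The adjoint group $\Ga$ is a closed subgroup scheme of $\SL(\g)$, and $\Ad:G\to\Ga$ has central kernel. By the \textit{entries} of $\sigma\in G(R)$, resp. of $\sigma-1$, we mean those of the matrix $\Ad\sigma$, resp. $\Ad\sigma-1$. For instance, $r$ or $-r$ is an entry of $x_\alpha(r)-1$. We write $y_\alpha$ for the $e_\alpha$-coordinate of $y\in\g(R)$ and set $\sigma_{\alpha\beta}:=(\sigma e_\beta)_\alpha$. If $\alpha$ is long and $y=\sigma e_\alpha$, then
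\begin{equation}\label{root}
{}^\sigma x_\alpha(r)\,v=v+r[y,v]-r^2\kappa(y,v)y\qquad\text{for all }v\in\g(R).
\end{equation}
We denote by $g\in\Ga(K[\Ga])$ the \textit{generic element}. Each $\sigma\in\Ga(R)$ is the image of $g$ under a homomorphism $K[\Ga]\to R$, $p\mapsto p(\sigma)$. The ring $K[\Ga]$ is a subring of the domain $\CC[\Ga]$.

\subsection{Elementary and congruence subgroups}
Let $\alpha,\beta,\alpha+\beta\in\Phi$. Chevalley's commutator formula gives
\begin{align}
[x_\alpha(r),x_\beta(t)]&=x_{\alpha+\beta}(\pm rt)&&\text{if $\alpha,\beta$ are long},\tag{R1}\\
[x_\alpha(r),x_\beta(t)]&=x_{\alpha+\beta}(c_{\alpha\beta}rt)&&\text{if $\alpha,\beta$ are short, $\alpha+\beta$ long},\tag{R2}\\
[x_\alpha(r),x_\beta(t)]&=x_{\alpha+\beta}(\pm rt)x_{\alpha+2\beta}(\pm rt^2)\zeta&&\text{if $\alpha$ is long, $\beta$ short}.\tag{R3}
\end{align}
Here $\zeta=1$ unless $\Phi=G_2$, in which case $\zeta$ is a product of long root elements with parameters in $\Z[r,t]$.

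\begin{definition}
For a nonunital subring $A\subseteq R$, let $E(A)$ be the group generated by all $x_\alpha(a)$ with $a\in A$, and let $C(A)$ be the group of all $\sigma\in G(R)$ such that the entries of $\sigma-1$ lie in $A$. For an ideal $I$, let $E(R,I)$ be the normal closure of $E(I)$ in $E(R)$.
\end{definition}

The image of $E(K)$ in $G(R)$ is again denoted by $E(K)$. The group $E(R)$ is perfect. We use the following known results; see \cite{taddei,ps} for (i), \cite{vas} or \cite[Theorem 1.1]{ss} for (ii) and (iii), and \cite{vas,hvz} for (iv).

\begin{theorem}\label{known}
Let $I$ be an ideal of $R$.
\begin{enumerate}[(i)]
\item $E(R)$ is stable under the conjugation action of $\Ga(R)$ on $G(R)$.
\item $[C(I),E(R)]=E(R,I)$.
\item If $H\leq G(R)$ is normalised by $E(R)$, then $E(R,J)\leq H\leq C(J)$ for some ideal $J$.
\item If $\Phi$ is simply laced, then $E(R,I^2)\leq E(I)$.
\end{enumerate}
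\end{theorem}

The following is a qualitative form of the reverse decomposition of unipotents, cf. \cite{preusserrev}.

\begin{corollary}\label{reverse}
Let $G=\Ga$, let $\alpha\in\Phi$ and let $p$ be an entry of $g-1$. Then $x_\alpha(p)=\prod_{j=1}^n{}^{\tau_j}g^{\pm1}$ for some $\tau_1,\dots,\tau_n\in E(K[G])$.
\end{corollary}
\begin{proof}
Apply Theorem \ref{known}(iii) to the group generated by the $E(K[G])$-conjugates of $g$.
\end{proof}

\subsection{The parabolic subgroup of a long root}
In this subsection $G=\Ga$. Let $\theta$ be a long root. Giving $e_\gamma$ the degree $\langle\gamma,\theta^\vee\rangle$ defines a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ with $\g_{\pm2}=Ke_{\pm\theta}$. Let $P_\theta$ be the parabolic subgroup corresponding to the roots of degree $\geq0$ and $Q_\theta$ its unipotent radical. The Levi subgroup $P_\theta\cap P_{-\theta}$ preserves the grading. The group $x_\theta(R)$ is central in $Q_\theta(R)$, and $Q_\theta(R)/x_\theta(R)\cong\g_1(R)$ as modules over the Levi subgroup.

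By the Bruhat decomposition, the open cell $Q_{-\theta}P_\theta$ is the nonvanishing locus of $g_{\theta\theta}$. Thus
\begin{equation}\label{cell}
\sigma_{\theta\theta}\in R^\times\iff\sigma\in Q_{-\theta}(R)P_\theta(R).
\end{equation}
If $u\in Q_{-\theta}(R)$ and $ue_\theta\in Re_\theta$, then the components of $ue_\theta$ of degree $1$ and $0$ show that $u=1$. Hence $P_\theta(R)$ is the stabiliser of $Re_\theta$.

We note that $\g_1$ and $\g_{-1}$ generate $\g$. Indeed, $\theta$ is a sum of two roots of degree $1$. The span of the roots of nonzero degree is stable under all reflections, so it contains $\Phi$. Therefore each root $\gamma$ of degree $0$ makes an acute angle with some root $\delta$ of degree $\pm1$, and $\gamma=\delta+(\gamma-\delta)$.

If $\Phi$ is simply laced and $\theta=\gamma+\delta$ with $\gamma,\delta\in\Phi$, then comparing degrees gives
\begin{equation}\label{proj}
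(x_\theta(1)-1)(x_\gamma(1)-1)(x_\delta(1)-1)v=[e_\theta,[e_\gamma,[e_\delta,v]]]=\pm\kappa(e_\theta,v)e_\theta.
\end{equation}
If $\Phi$ is not simply laced, then $x_\alpha(t)$ is a polynomial in $t$ of degree at most $2$ (at most $3$ for $G_2$). By interpolation, the $K$-span of $E(K)$ in $\operatorname{End}(\g)$ then contains every $\ad e_\alpha$.

\begin{lemma}\label{entries}
Let $B$ be a $K$-subalgebra of $R$ and $\sigma\in G(R)$. Each of the following conditions implies $\sigma\in G(B)$.
\begin{enumerate}[(i)]
\item $\sigma_{\alpha\beta}\in B$ for all $\alpha,\beta\in\Phi$.
\item ${}^\sigma E(K)\leq G(B)$.
\end{enumerate}
In particular, $K[G]$ is generated by the entries of the matrices ${}^g\tau$, $\tau\in E(K)$.
\end{lemma}
\begin{proof}
The $e_\gamma$ generate $\g$ and every root is a sum of two roots. So it suffices to show that $\sigma e_{\alpha+\beta}=c_{\alpha\beta}^{-1}[\sigma e_\alpha,\sigma e_\beta]$ lies in $\g(B)$ whenever $\alpha+\beta\in\Phi$.

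(i) The Cartan component of $[y,z]$ is $\sum_\lambda y_\lambda z_{-\lambda}h_\lambda$, which involves only root coordinates.

(ii) If $\Phi$ is not simply laced, then $\ad(\sigma e_\beta)=\sigma(\ad e_\beta)\sigma^{-1}$ has entries in $B$. Each $y_\alpha$ is a $K^\times$-multiple of an entry of $\ad y$, so (i) applies. Now let $\Phi$ be simply laced. By \eqref{proj} and the transitivity of the Weyl group, the span of $E(K)$ contains all operators $v\mapsto\kappa(e_\beta,v)e_\alpha$. Conjugating by $\sigma$ and evaluating at $e_{-\lambda}$, we get $\sigma_{\lambda\beta}\cdot\sigma e_\alpha\in\g(B)$ for all roots $\alpha,\beta,\lambda$. Since the Cartan subalgebra is abelian, it follows that $[\sigma e_\alpha,\sigma e_\beta]\in\g(B)$.

The last assertion is (ii) for $\sigma=g$.
\end{proof}

\section{The lower and upper level of an overgroup of $E(K)$}
By an \textit{overgroup} we mean a group $M$ with $E(K)\leq M\leq G(R)$.

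\begin{lemma}\label{level}
For an overgroup $M$, the set $\{r\in R\mid x_\alpha(r)\in M\}$ is a $K$-subalgebra of $R$ independent of $\alpha$.
\end{lemma}
\begin{proof}
The set is an additive group containing the image of $K$. By the action of the Weyl group it depends only on the length of $\alpha$; call it $B_l$ for long and $B_s$ for short roots. If $\Phi$ is simply laced or $G_2$, then $B_l$ is an algebra by (R1).

Suppose there are two root lengths and let $r\in B_l$. If $\Phi\neq G_2$, the quotient of the commutators (R3) for $t=\pm\frac12$ is $x_{\alpha+\beta}(\pm r)$. If $\Phi=G_2$ and $t=\pm1$, then $\zeta\in M$, so $x_{\alpha+\beta}(\pm rt)x_{\alpha+2\beta}(\pm r)\in M$. The product of these two elements is $x_{\alpha+2\beta}(\pm2r)x_{2\alpha+3\beta}(\pm3r^2)$, and we may replace $r$ by $r/2$. In both cases $B_l\subseteq B_s$. By (R2), $cB_sB_s\subseteq B_l$ for some $c\in K^\times$. Since $B_s$ contains the image of $K$, the lemma follows.
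\end{proof}

For the rest of the section, $G=\Ga$.

\begin{definition}
The algebra in Lemma \ref{level} is the \textit{lower level} $L(M)$ of $M$. The $K$-algebra generated by the entries of the elements of $M$ is the \textit{upper level} $U(M)$. We call $M$ \textit{standard} if $L(M)=U(M)$. We call $R$ \textit{standard} if all overgroups in $G(R)$ are standard.
\end{definition}

We always have $L(M)\subseteq U(M)$ and $E(L(M))\leq M\leq G(U(M))$. The algebra $K$ is standard, and so is every subalgebra of a standard algebra. The next lemma is a version of the usual extraction of unipotents from a parabolic subgroup, cf. \cite{stepdl}.

\begin{lemma}\label{parabolic}
Let $M$ be an overgroup, $B=L(M)$ and $\theta$ a long root. Then $M\cap P_\theta(R)\leq G(B)$.
\end{lemma}
\begin{proof}
Order the roots so that $\theta$ is highest, and let $N$ be the unipotent subgroup corresponding to the positive roots. Set $Y:=\{u\in N(R)\mid{}^uE(B)\leq M\}$. Then $M\cap N(R)\subseteq Y$ and $YN(B)=Y$.

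\textbf{Step 1.} We show that $Y=N(B)$. Let $N_k\leq N(R)$ be generated by the root subgroups of height $\geq k$. We prove $Y\cap N_k\subseteq N(B)$ by descending induction on $k$. If $x_\theta(r)\in Y$, then $r\in B$ by (R1), or by (R3) with $t=\pm\frac12$. Now let $k$ be less than the height of $\theta$ and $u\in Y\cap N_k$. Write $u\equiv\prod x_\gamma(r_\gamma)\bmod N_{k+1}$, where $\gamma$ runs over the roots of height $k$. Given $\gamma$, choose a simple root $\delta$ with $\gamma+\delta\in\Phi$. Then $[u,x_\delta(1)]\in M\cap N_{k+1}\subseteq N(B)$, and its coordinate at $\gamma+\delta$ is $c_{\gamma\delta}r_\gamma$. So all $r_\gamma$ lie in $B$, and the induction hypothesis applies to $u(\prod x_\gamma(r_\gamma))^{-1}$.

\textbf{Step 2.} Let $\sigma\in M\cap P_\theta(R)$ and write $\sigma=ud$ with $u\in Q_\theta(R)$ and $d$ in the Levi subgroup. By Step 1, $M\cap Q_\theta(R)=Q_\theta(B)$, and $\sigma$ normalises this group. Hence $d^{\pm1}$ preserves $\g_1(B)$. As $\kappa$ pairs $\g_1$ and $\g_{-1}$ perfectly, $d$ also preserves $\g_{-1}(B)$. Therefore $d\in G(B)$. By Theorem \ref{known}(i), ${}^uE(B)={}^\sigma E(B)\leq M$. Thus $u\in Y=N(B)$.
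\end{proof}

\begin{lemma}\label{quotient}
Let $\Phi$ be simply laced, $M$ an overgroup and $I$ an ideal with $E(R,I)\leq M$. If the image $\bar M$ of $M$ in $G(R/I)$ is standard, then so is $M$.
\end{lemma}
\begin{proof}
Suppose $x_\alpha(r)\tau\in M$ with $\tau\in C(I)$, and let $\alpha+\beta\in\Phi$. By Theorem \ref{known}(ii), $[x_\alpha(r)\tau,x_\beta(1)]\in E(R,I)x_{\alpha+\beta}(\pm r)$, so $r\in L(M)$. Hence $L(\bar M)=L(M)/I$, while $U(\bar M)=U(M)/I$.
\end{proof}

\begin{lemma}\label{product}
Let $\Phi$ be simply laced and let $J_1,J_2$ be ideals of $R$. If $R/J_1$ and $R/J_2$ are standard, then so is $R/J_1J_2$.
\end{lemma}
\begin{proof}
We may assume $J_1J_2=0$. Let $M$ be an overgroup. Passing to a subalgebra, we may also assume $R=U(M)$. Then the image of $M$ in $G(R/J_i)$ contains $E(R/J_i)$, that is, $E(R)\leq M\,C(J_i)$ for $i=1,2$. The groups $C(J_1)$ and $C(J_2)$ commute, so $M_1:=M\cap C(J_1)$ is normalised by $E(R)$. Hence $E(R,I)\leq M_1\leq C(I)$ for an ideal $I\subseteq J_1$. By Lemma \ref{quotient} we may factor out $I$. Then $M\to G(R/J_1)$ is injective and its image contains $E(R/J_1)$.

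Put $B:=L(M)$ and fix roots with $\theta=\gamma+\delta$. Given $r\in R$, choose $\sigma\in M$ congruent to $x_\theta(r)$ modulo $J_1$. By injectivity, $\sigma$ commutes with $x_\theta(1)$, $x_\gamma(1)$ and $x_\delta(1)$. It therefore stabilises the image $Re_\theta$ of the operator \eqref{proj}. Lemma \ref{parabolic} gives $\sigma\in G(B)$, whence $r\in B+J_1$. So $E(B)$ maps onto $E(R/J_1)$, and injectivity yields $M\cap E(R)=E(B)$. Thus ${}^\tau E(K)\leq E(B)$ for every $\tau\in M$, and $M\leq G(B)$ by Lemma \ref{entries}.
\end{proof}

\begin{proposition}\label{conductor}
Let $\Phi$ be simply laced and $M$ an overgroup. Suppose that $L(M)$ contains an ideal $I$ of $R$ such that $R/I$ is Noetherian and, for every prime $\mathfrak p\supseteq I$, the ring $R/\mathfrak p$ is $\Z$ or a finite field. Then $M$ is standard.
\end{proposition}
\begin{proof}
By a theorem of Burgoyne, Griess and Lyons \cite{bgl} (see also \cite{nuzhin}), a finite subgroup of $G(\overline{\F}_p)$ containing $E(\F_p)$ lies between $E(k)$ and $G(k)$ for some finite field $k$. (Recall that $G$ is adjoint, simply laced and of rank at least $2$.) So finite fields are standard, and hence so are all the $R/\mathfrak p$. The zero ideal of $R/I$ is a product of primes. By Lemma \ref{product}, $R/I$ is standard, and then so is $R/I^2$. Since $E(R,I^2)\leq E(I)\leq M$, Lemma \ref{quotient} completes the proof.
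\end{proof}

\section{The ring attached to a homomorphism}
In this section $G$ need not be adjoint. Let $E(R)\leq\Gamma\leq G(R)$ and let $\phi:\Gamma\to\LL$ be a homomorphism to a locally compact group. The construction below is a topological analogue of the algebraic rings of \cite{ks,rap}.

\begin{lemma}\label{ring}
There are a locally compact ring $\hat R$, a ring homomorphism $f:R\to\hat R$ with dense image, and closed embeddings of topological groups $\hat x_\alpha:(\hat R,+)\to\LL$ such that $\hat x_\alpha(f(r))=\phi(x_\alpha(r))$ for all $\alpha\in\Phi$ and $r\in R$.
\end{lemma}
\begin{proof}
Let $X_\alpha$ be the closure of $\phi(x_\alpha(R))$, a locally compact abelian group. Apply Lemma \ref{level} over the polynomial ring $K[s,t]$. It shows that $x_\beta(s)$ is a word in $x_\alpha(s)$, and $x_\alpha(st)$ a word in $x_\alpha(s)$ and $x_\alpha(t)$, with constants from $E(K)$. Applying $\phi$ to the constants, we obtain continuous maps $X_\alpha\to X_\beta$ and $X_\alpha\times X_\alpha\to X_\alpha$. By density, the maps $X_\alpha\to X_\beta$ and $X_\beta\to X_\alpha$ are mutually inverse homomorphisms, and the last map makes $X_\alpha$ a commutative topological ring. Take $\hat R:=X_\alpha$ and $f:=\phi\circ x_\alpha$ for a fixed $\alpha$.
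\end{proof}

\begin{definition}
A subset of $\Gamma$ (resp. $R$) is \textit{bounded} if its image under $\phi$ (resp. $f$) is relatively compact. We call $\phi$ \textit{tame} if, for every bounded $X\subseteq\Gamma$, the entries of the elements of $X$ form a bounded set.
\end{definition}

Polynomials over $R$ map bounded sets to bounded sets. If $V$ is an open subgroup of $\LL$, then a bounded subset of $\Gamma$ meets only finitely many cosets of $\phi^{-1}(V)$. So tameness may be tested on bounded subsets of $\phi^{-1}(V)$.

\section{The groups of types $A_l$, $D_l$ and $E_l$}
Throughout this section $\Phi$ is simply laced, so that $K=\Z$, and $G=\Ga$. We prove that every homomorphism to a locally compact group is tame.

\subsection{Totally disconnected groups}
The first lemma and its method of proof are due to Shalom and Willis \cite{sw}.

\begin{lemma}\label{fixed}
If $\phi:E(\Z)\to\LL$ is a homomorphism to a totally disconnected locally compact group, then $\phi(E(\Z))$ normalises a compact open subgroup of $\LL$.
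\end{lemma}
\begin{proof}
For a compact open subgroup $V$, the function $i_V(x):=[{}^xV:{}^xV\cap V]$ is submultiplicative. The scale $s(x):=\min_Vi_V(x)$ satisfies $s(x^n)=s(x)^n$ for $n\geq1$, and $x$ normalises a compact open subgroup if $s(x)=s(x^{-1})=1$; see \cite{willis} and \cite[Section 2]{sw}.

Fix $V$ and let $x=\phi(x_\alpha(\pm1))$. By (R1) there are $y,z$ with $x^{n^2}=[y^n,z^n]$ for all $n$. Hence $s(x)^{n^2}\leq c^n$ for a constant $c$, and $s(x)=1$. It follows that $i_V$ is bounded on each $\phi(x_\alpha(\Z))$. Since $E(\Z)$ is a product of finitely many root subgroups \cite{ck,tavgen}, $i_V$ is bounded on $\phi(E(\Z))$. By \cite{bl}, this implies that $\phi(E(\Z))$ normalises a subgroup commensurable with $V$. The closure of that subgroup is compact and open.
\end{proof}

Let $F$ be the free group on $a,b$. For $w\in F$, let $p_w(t)\in\Z[t]$ be the $(2,1)$-entry of $w(t_{12}(1),t_{21}(t))\in\SL_2(\Z[t])$. The point of the next lemma is that $\tau_1$ and $\tau_2$ do not depend on $w$.

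\begin{lemma}\label{words}
Let $\theta,\beta\in\Phi$, $\sigma\in G(R)$ and $\xi:=\sigma_{-\theta,\beta}$. For $w\in F$ put $\hat w:=w(x_\theta(1),{}^\sigma x_\beta(1))$. There are $n\geq1$ and $\tau_1,\tau_2\in E(R)$ such that
\[[[x_\theta(1),{}^{\hat w}\tau_1],\tau_2]=x_\theta(\xi^np_w(\xi))\qquad\text{for all }w\in F.\]
\end{lemma}
\begin{proof}
It suffices to treat $R=\Z[G]$ and $\sigma=g$. Then $R$ embeds in $R':=R[\xi^{-1}]$. Choose $\nu\in E(\Z)$ with $\nu e_{-\theta}=\pm e_\beta$. Applying \eqref{cell} to $\sigma\nu$ and the root $-\theta$, we find $u\in Q_\theta(R')$ with $\sigma e_\beta=\xi\,ue_{-\theta}$. By \eqref{root}, ${}^\sigma x_\beta(1)={}^ux_{-\theta}(\xi)$. Moreover, $u$ commutes with $x_\theta(1)$.

Choose a subsystem of type $A_2$ containing $\theta$ and write its root elements as $t_{ij}(r)$, with $t_{12}=x_\theta$ and $t_{21}=x_{-\theta}$. Then $\hat w={}^uW$, where $W=w(t_{12}(1),t_{21}(\xi))$. The root of $t_{13}$ has degree $1$, so there is an $\eta\in R'$ such that ${}^ut_{13}(r)=t_{13}(r)t_{12}(\eta r)$ for all $r\in R'$. Choose $n$ with $\eta\xi^n\in R$. Then $\tau_1:={}^ut_{13}(\xi^n)$ and $\tau_2:=t_{32}(1)$ lie in $E(R)$. Put $z:=\xi^np_w(\xi)$. We have ${}^Wt_{13}(\xi^n)=t_{13}(z')t_{23}(z)$ for some $z'$, and therefore
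\[[x_\theta(1),{}^{\hat w}\tau_1]={}^u[t_{12}(1),t_{13}(z')t_{23}(z)]={}^ut_{13}(z)=t_{13}(z)t_{12}(\eta z).\]
The commutator of this element with $t_{32}(1)$ is $t_{12}(z)$.
\end{proof}

\begin{proposition}\label{td}
Let $\phi:E(R)\to\LL$ be a homomorphism to a locally compact group, and let $V$ be a compact open subgroup normalised by $\phi(E(\Z))$. Put $H:=\phi^{-1}(V)$. Then the overgroup $M:=HE(\Z)$ is standard.
\end{proposition}
\begin{proof}
Since $H\lhd M$, the set $A:=\{r\mid x_\alpha(r)\in H\}$ is an ideal of $L(M)$ independent of $\alpha$. It is the preimage of a compact open subgroup of $\hat R$. So $A$ is bounded, and a bounded subset of $R$ meets only finitely many cosets of $A$. Let $B_0$ be the ring $\Z1+A$, and fix $\sigma\in H$. We must show that $\sigma\in G(L(M))$.

Let $\theta,\beta\in\Phi$ and $\xi:=\sigma_{-\theta,\beta}$. Let $\Delta\lhd F$ consist of the words $w$ with $w(x_\theta(1),x_\beta(1))=1$. Since ${}^\sigma x_\beta(1)$ and $x_\beta(1)$ agree in $M/H$, we have $\hat w\in H$ for all $w\in\Delta$. As $H$ is bounded, Lemma \ref{words} shows that
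\begin{equation}\label{finite}
\{\xi^np_w(\xi)\mid w\in\Delta\}\text{ meets only finitely many cosets of }A.
\end{equation}

\textbf{Step 1.} We show that $\xi$ is integral over $B_0$. If $\beta\neq-\theta$, then $F/\Delta$ is nilpotent of class at most $2$, so $w:=[a,b][a^{-1},b]\in\Delta$. If $\beta=-\theta$, then $w:=(ab^{-1})^6\in\Delta$, since this relation holds in $\SL_2(\Z)$. In both cases $w$ is a product of blocks $a^\epsilon b^{\epsilon'}$ with $\epsilon,\epsilon'\in\{\pm1\}$. Now
\[t_{12}(\epsilon)t_{21}(\epsilon't)=\begin{pmatrix}1&\epsilon\\0&1\end{pmatrix}+t\begin{pmatrix}\epsilon\epsilon'&0\\ \epsilon'&0\end{pmatrix}.\]
So if $w'$ is a product of $m\geq1$ blocks, then $p_{w'}$ has degree $m$ and leading coefficient $\pm1$. By \eqref{finite} there are $j>k\geq1$ with $\xi^n(p_{w^j}(\xi)-p_{w^k}(\xi))\in A$. This is an integral equation for $\xi$.

\textbf{Step 2.} Let $S$ be the ring generated by $B_0$ and all the $\sigma_{\alpha\beta}$, and let $\chi:S\to\CC$ be a ring homomorphism with $\chi(A)=0$. We show that $z:=\chi(\xi)$ is $0$ or $1$. Since $\theta$ and $\beta$ are arbitrary, this will give $\chi(S)=\Z$.

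Suppose $z\neq0$. The homomorphism $F\to\SL_2(\CC)$ given by $a\mapsto t_{12}(1)$, $b\mapsto t_{21}(z)$ has Zariski dense image. So the Zariski closure of the image of $\Delta$ is normal in $\SL_2(\CC)$. By \eqref{finite}, the $(2,1)$-entry takes only finitely many values on it. Hence $\Delta$ maps into $\{\pm1\}$. Since $\operatorname{PSL}_2(\CC)$ is not nilpotent, $\beta=-\theta$. Then $ab^{-1}a\equiv b^{-1}ab^{-1}\bmod\Delta$. Comparing the first rows of the images gives $(1-z,2-z)=\pm(1-z,1)$, so $z=1$.

\textbf{Step 3.} By Step 1, $S$ is generated as a $B_0$-module by finitely many elements $s_1=1,s_2,\dots,s_m$. Put
\[I:=\{r\in S\mid rS\subseteq A\}=\{r\in R\mid rs_1,\dots,rs_m\in A\}.\]
This is an ideal of $S$ contained in $A$. It is the preimage of an open subgroup of $\hat R$, so $A/I$ is finite. Hence $B_0/I$ and $S/I$ are finitely generated abelian groups. Let $\mathfrak p\supseteq I$ be a prime of $S$. Either $S/\mathfrak p$ is a finite field, or it embeds in $\CC$. In the second case the finite group $A/I$ maps to zero, and $S/\mathfrak p=\Z$ by Step 2. By Proposition \ref{conductor}, the overgroup $M\cap G(S)$ is standard. It contains $\sigma$ by Lemma \ref{entries}, so $\sigma\in G(L(M))$.
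\end{proof}

\subsection{Lie groups}
The next proof uses the classical device of taking logarithms of unipotent elements.

\begin{lemma}\label{linear}
Every homomorphism $\rho:E(R)\to\GL_d(\CC)$ is tame.
\end{lemma}
\begin{proof}
For $\gamma+\delta\in\Phi$, the Zariski closure of $\rho(\langle x_\gamma(R),x_\delta(R)\rangle)$ is nilpotent. Let $m$ be a common multiple of the numbers of components of these groups. Commutators in a connected soluble algebraic group are unipotent, so all $\rho(x_\alpha(m^2r))$ are unipotent by (R1). Define additive maps
\[\nu_\alpha(r):=m^{-2}\log\rho(x_\alpha(m^2r)).\]
The elements $\rho(x_\alpha(r))\exp(-\nu_\alpha(r))$ form an abelian subgroup of $\GL_d(\CC)$ of finite exponent, hence a finite group. So a subset of $R$ is bounded as soon as its image under $\nu_\alpha$ is bounded in $\mathfrak{gl}_d(\CC)$. It is therefore enough to prove
\begin{equation}\label{log}
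(\ad\nu_\alpha(1))^2\bigl(\rho(\sigma)\nu_\beta(1)\rho(\sigma)^{-1}\bigr)=-2\nu_\alpha(\sigma_{-\alpha,\beta})
\end{equation}
for all $\sigma\in E(R)$ and $\alpha,\beta\in\Phi$, because the $g_{\alpha\beta}$ generate $\Z[G]$ by Lemma \ref{entries}.

Let $\beta\neq-\alpha$. With the convention that terms indexed by $\alpha+\beta$ vanish if $\alpha+\beta\notin\Phi$, the commutator formula gives
\begin{equation}\label{conj}
\rho(x_\alpha(r))\nu_\beta(s)\rho(x_\alpha(r))^{-1}=\nu_\beta(s)+c_{\alpha\beta}\nu_{\alpha+\beta}(rs).
\end{equation}
Replacing $r$ by $km^2r$ and comparing the terms linear in $k\in\Z$, we get $[\nu_\alpha(r),\nu_\beta(s)]=c_{\alpha\beta}\nu_{\alpha+\beta}(rs)$. Hence the additive subgroups
\[\kk_\alpha:=\{(re_\alpha,\nu_\alpha(r))\mid r\in R\}\]
of the Lie ring $\g(R)\times\mathfrak{gl}_d(\CC)$ satisfy $[\kk_\alpha,\kk_\beta]=\kk_{\alpha+\beta}$ for $\beta\neq-\alpha$. The Jacobi identity gives $[[\kk_\alpha,\kk_{-\alpha}],\kk_\beta]\subseteq\kk_\beta$, first for $\beta\neq\pm\alpha$, and then for $\beta=\pm\alpha$ by writing $\beta$ as a sum of two roots. So the Lie ring generated by the $\kk_\alpha$ is
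\[\kk=\sum_\alpha[\kk_\alpha,\kk_{-\alpha}]+\sum_\alpha\kk_\alpha.\]
For each $\alpha$ it is already generated by the $\kk_\beta$ with $\beta\neq-\alpha$. Thus \eqref{conj} shows that $\kk$ is stable under the diagonal action of $E(R)$. In particular, it contains $v:=(\sigma e_\beta,\rho(\sigma)\nu_\beta(1)\rho(\sigma)^{-1})$ for all $\sigma$ and $\beta$. The square of $\ad(e_\alpha,\nu_\alpha(1))$ maps $\kk$ into $\kk_\alpha$, and the image of $v$ has first component $-2\sigma_{-\alpha,\beta}e_\alpha$. Its second component yields \eqref{log}.
\end{proof}

\begin{lemma}\label{lie}
Every homomorphism $\phi:E(R)\to\LL$ to a Lie group is tame.
\end{lemma}
\begin{proof}
Let $\rho$ be the composite of $\phi$ with the adjoint representation of $\LL$ on its Lie algebra $\mathfrak l$. Let $X\subseteq\phi^{-1}(\LL^0)$ be bounded and let $p$ be an entry of $g-1$. By Corollary \ref{reverse},
\begin{equation}\label{rev}
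x_\alpha(p(\sigma))=\prod_j{}^{\tau_j(\sigma)}\sigma^{\pm1},
\end{equation}
where each $\tau_j(\sigma)$ is a fixed product of root elements whose parameters are polynomials in the entries of $\sigma$. By Lemma \ref{linear}, the $\rho(\tau_j(\sigma))$ with $\sigma\in X$ lie in a compact subset of $\GL(\mathfrak l)$. Moreover, $\phi(X)\subseteq(\exp D)^k$ for some compact $D\subseteq\mathfrak l$ and some $k$. Since ${}^{\phi(\tau)}\exp v=\exp(\rho(\tau)v)$, the right hand side of \eqref{rev} is bounded for $\sigma\in X$. Hence $p(X)$ is bounded.
\end{proof}

\subsection{Arbitrary locally compact groups}
\begin{theorem}\label{cont1}
Let $E(R)\leq\Gamma\leq G(R)$ and let $\phi:\Gamma\to\LL$ be a homomorphism to a locally compact group. If $(\sigma_i)$ is a net in $\Gamma$ with $\phi(\sigma_i)\to1$, then $\phi(x_\alpha(p(\sigma_i)))\to1$ for every root $\alpha$ and every entry $p$ of $g-1$.
\end{theorem}
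\begin{proof}
\textbf{Step 1.} We show that $\phi|_{E(R)}$ is tame. By Lemma \ref{fixed}, applied to $\LL/\LL^0$, there is an open subgroup $V$ normalised by $\phi(E(\Z))$ such that $V/\LL^0$ is compact. Put $H:=E(R)\cap\phi^{-1}(V)$. By Proposition \ref{td}, again applied to $\LL/\LL^0$, there is a subring $B$ with
\[E(B)\leq HE(\Z)\leq G(B).\]
The almost connected group $V$ has a largest compact normal subgroup $W$, and $V/W$ is a Lie group \cite[Chapter IV]{mz}. So $W$ is normal in the open subgroup $\LL_1:=V\phi(E(\Z))$, and $\LL_1/W$ is a Lie group. By Lemma \ref{lie}, $E(B)\to\LL_1/W$ is tame. Since $W$ is compact, $\phi|_{E(B)}$ is tame as well.

Let $X\subseteq H$ be bounded. For each $\tau\in E(\Z)$, the set $\{{}^\sigma\tau\mid\sigma\in X\}$ is bounded, and it lies in $E(B)$ by Theorem \ref{known}(i). So its entries are bounded. By the last assertion of Lemma \ref{entries}, the entries of $X$ are bounded.

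\textbf{Step 2.} The argument of the previous paragraph, with $\Gamma$ and $R$ in place of $H$ and $B$, now shows that $\phi$ is tame. The net $(\sigma_i)$ is eventually bounded, because $\LL$ is locally compact. Hence the elements $\phi(\tau_j(\sigma_i))$ from \eqref{rev} eventually lie in a compact set. Conjugating a net that tends to $1$ by elements of a compact set gives a net that tends to $1$. The assertion now follows from \eqref{rev}.
\end{proof}

\section{The groups of types $B_l$, $C_l$, $F_4$ and $G_2$}
Throughout this section $\Phi$ is not simply laced and $G=\Ga$. We show that every $K$-algebra is standard. For $B_l$, $C_l$ and $F_4$ this is essentially Stepanov's theorem \cite{stepdl}, and we follow his method. The identities in Lemma \ref{small} are of the kind studied in \cite{tomanov,gordeev}. We include proofs in order to cover all types over our base ring $K$.

Let $w_\alpha(t)$ and $\alpha^\vee(t)$ be the usual monomial and diagonal elements of the $\SL_2$ of $\alpha$. Define $s\in E(K)$ as follows.
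\begin{itemize}
\item For $C_l$, let $s:=\alpha^\vee(-1)$ with $\alpha$ long. For $F_4$, let $s:=\beta^\vee(-1)$ with $\beta$ short.
\item For $B_l$, with short roots $\pm\epsilon_i$, put $s_0:=\prod_{i\leq l/2}(\epsilon_{2i-1}-\epsilon_{2i})^\vee(-1)$. Let $s:=s_0$ if $l$ is even and $s:=s_0w_{\epsilon_l}(1)$ if $l$ is odd. In the latter case $s$ is conjugate over $\CC$ to $s_0\epsilon_l^\vee(\sqrt{-1})$.
\item For $G_2$, let $s:=w_\beta(-1)x_\beta(-1)$ with $\beta$ short. This is the image of the matrix $\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$, so it is conjugate over $\CC$ to $\beta^\vee(\omega)$, where $\omega$ is a primitive cube root of unity.
\end{itemize}
In each case $s$ is nontrivial modulo every maximal ideal of $K$, and it is conjugate in $G(\CC)$ to an element of the standard torus $T$ on which all long roots are trivial. If $\Phi\neq G_2$, then $s^2=1$.

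\begin{lemma}\label{small}
Let $\theta$ be a long root, $\sigma\in G(R)$ and $a:={}^\sigma s$. Then $\kappa(ae_\theta,e_\theta)=0$. If $\Phi\neq G_2$, then also $[ae_\theta,e_\theta]=0$.
\end{lemma}
\begin{proof}
Since $K[G]\subseteq\CC[G]$, we may take $R=\CC$ and replace $s$ by its conjugate in $T$. Let $\OO$ be the orbit of $e_\theta$. We have to compute $\kappa(sy,y)$ and $[sy,y]$ for $y\in\OO$.

Let $\Phi\neq G_2$ and suppose $\kappa(sy,y)\neq0$. By \eqref{cell}, the pair $(y,sy)$ is conjugate to $(e_\theta,ce_{-\theta})$ with $c\neq0$. So it generates a copy of $\mathfrak{sl}_2$ whose nonzero nilpotent elements lie in $\OO$. On this algebra $s$ induces a nontrivial involution, which negates some nonzero nilpotent element. Hence the $(-1)$-eigenspace of $s$ meets the projective variety $\mathbb P(\OO)=G/P_\theta$ in a nonempty closed $T$-stable set. By Borel's fixed point theorem, this eigenspace contains a long root vector, a contradiction. Thus $\kappa(sy,y)=0$ on $\OO$. Differentiating gives $2\kappa(sy,[v,y])=0$ for all $v$, that is, $[sy,y]=0$.

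Let $\Phi=G_2$. Let $y_0$ be the Cartan component of $y$ and put $q_\delta:=\kappa(e_\delta,e_{-\delta})y_\delta y_{-\delta}$. From $\kappa(y,y)=0$ we get $\sum q_\delta=-\kappa(y_0,y_0)$. For $h$ in the Cartan subalgebra, pair the identity $[y,[y,h]]=-2\kappa(y,h)y$ with $h$. This gives $\sum\delta(h)^2q_\delta=-2\kappa(y_0,h)^2$. Summing over an orthonormal basis, we get $\sum|\delta|^2q_\delta=-2\kappa(y_0,y_0)$, where $|\delta|^2=2$ for long roots. It follows that $\sum_{\delta\text{ short}}q_\delta=0$. Since $q_\delta=q_{-\delta}$ and $\delta(s)+\delta(s)^{-1}=-1$ for short $\delta$, we conclude that
\[\kappa(sy,y)=\kappa(y,y)-\tfrac32\sum_{\delta\text{ short}}q_\delta=0.\qedhere\]
\end{proof}

\begin{proposition}\label{allstandard}
Every $K$-algebra $R$ is standard.
\end{proposition}
\begin{proof}
Let $M$ be an overgroup, $B:=L(M)$ and $\theta$ a long root. For $\sigma\in M$ put $a:={}^\sigma s\in M$ and $b:={}^ax_\theta(1)\in M$.

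\textbf{Case 1.} Suppose $\Phi\neq G_2$. By \eqref{root} and Lemma \ref{small}, $b$ fixes $e_\theta$. So $b\in G(B)$ by Lemma \ref{parabolic}. Let $\tau\in E(K)$. Replacing $\sigma$ by $\tau^{-1}\sigma$ and conjugating by $\tau$, we get ${}^a({}^\tau x_\theta(1))\in G(B)$. By Theorem \ref{known}(iii), the $E(K)$-conjugates of $x_\theta(1)$ generate $E(K)$, and so do those of $s$. Hence ${}^\sigma s\in G(B)$ by Lemma \ref{entries}. Replacing $\sigma$ by $\sigma\tau$, we obtain ${}^\sigma E(K)\leq G(B)$. By the same lemma, $\sigma\in G(B)$.

\textbf{Case 2.} Suppose $\Phi=G_2$. With $\beta$ as in the definition of $s$, choose $\theta$ with $\langle\theta,\beta^\vee\rangle=3$. Then $\gamma:=3\beta-\theta$ is a long root of degree $1$, and $se_\theta=\pm e_{-\gamma}$. By Lemma \ref{small}, $z:=be_\theta=e_\theta+[ae_\theta,e_\theta]$ lies in $\g_1(R)+\g_2(R)$. Hence $c:={}^bx_\theta(1)$ fixes $e_\theta$, and $c\in G(B)$ by Lemma \ref{parabolic}. Since $c-c^{-1}=2\ad z$, we get $z_{\theta-\gamma}\in B$. This means that
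\begin{equation}\label{g2}
\kappa(\sigma s\sigma^{-1}e_\theta,e_\gamma)\in B\qquad\text{for all }\sigma\in M.
\end{equation}
Replace $\sigma$ in \eqref{g2} by ${}^\sigma x_\theta(t)$. By \eqref{root}, the result is a polynomial in $t$ of degree at most $4$. Its values at $t=0,\pm1,\pm2$ lie in $B$, and hence so do its coefficients. The coefficient of $t$ is $\kappa(\sigma e_\theta,v_0)$, where
\[v_0=[se_\theta,e_\gamma]-[e_\theta,s^{-1}e_\gamma]=\pm s^{-1}(s-1)h_\gamma.\]
The $e_{-\beta}$-coordinate of $sh_\gamma$ is $\pm\beta(h_\gamma)=\pm1$, so $v_0$ is nonzero modulo every prime $p\geq5$.

An $E(K)$-stable $K$-submodule of $\g$ is an ideal, and $\g(\F_p)$ is simple for $p\geq5$. So such a submodule equals $\g$ if it contains $v_0$ or $e_\theta$. Apply this first to $\{v\mid\kappa(Me_\theta,v)\subseteq B\}$, which contains $v_0$, and then to $\{v\mid\kappa(Mv,\g)\subseteq B\}$, which therefore contains $e_\theta$. We obtain $\sigma_{\alpha\delta}\in B$ for all $\sigma\in M$ and $\alpha,\delta\in\Phi$. Lemma \ref{entries} completes the proof.
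\end{proof}

\begin{theorem}\label{cont2}
The statement of Theorem \ref{cont1} also holds if $\Phi$ is not simply laced.
\end{theorem}
\begin{proof}
The overgroup $\langle g,E(K)\rangle\leq G(K[G])$ is standard. So $x_\alpha(p)=w(g)$ for a word $w$ with constants from $E(K)$. Specialising $g$ to $1$ gives $w(1)=1$. Hence $\phi(x_\alpha(p(\sigma_i)))=\phi(w(\sigma_i))\to1$.
\end{proof}

\section{The locally compact completions and the commensurated subgroups}
In this section $\Phi$ is of any type, $G$ need not be adjoint, and $R$ is any $K$-algebra.

\begin{theorem}\label{thmA}
Let $E(R)\leq\Gamma\leq G(R)$ and let $\phi:\Gamma\to\LL$ be a homomorphism with dense image to a locally compact group. Then there are a locally compact ring $\hat R$, a ring homomorphism $f:R\to\hat R$ with dense image and a continuous homomorphism $\psi:\LL\to\Ga(\hat R)$ with the following properties.
\begin{enumerate}[(i)]
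\item $\psi(\phi(\sigma))=f(\Ad\sigma)$ for all $\sigma\in\Gamma$.
\item $\psi$ maps the closure of $\phi(x_\alpha(R))$ homeomorphically onto $x_\alpha(\hat R)$, for each $\alpha\in\Phi$. In particular, $\Ea(\hat R)\leq\psi(\LL)\leq\Ga(\hat R)$.
\item The kernel of $\psi$ is the centraliser of $\phi(E(R))$. If $\Gamma=E(R)$, it is the centre of $\LL$.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $\hat R$, $f$ and $\hat x_\alpha$ from Lemma \ref{ring}. The closure $Z$ of $\phi(\Gamma\cap\ker\Ad)$ is central in $\LL$, and $\phi$ induces a homomorphism $\Ad\Gamma\to\LL/Z$. Suppose $\phi(\sigma_i)\to1$, and let $r_i$ be the entry of $\sigma_i-1$ at a fixed position. By Theorems \ref{cont1} and \ref{cont2}, $\phi(x_\alpha(r_i))\to1$ in $\LL/Z$ for every $\alpha$. By (R1) or (R2) there are roots $\alpha,\beta$ and a $t\in K$ with $[x_\alpha(r),x_\beta(t)]=x_{\alpha+\beta}(r)$ for all $r$. The commutator map of $\LL$ factors continuously through $\LL/Z\times\LL/Z$. Hence $\phi(x_{\alpha+\beta}(r_i))\to1$ in $\LL$, that is, $f(r_i)\to0$.

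Thus $\phi(\sigma)\mapsto f(\Ad\sigma)$ is a well-defined continuous homomorphism on $\phi(\Gamma)$. The group $\Ga(\hat R)$ is locally compact, hence complete, so this homomorphism extends to $\LL$. This proves (i). By continuity $\psi(\hat x_\alpha(r))=x_\alpha(r)$ for all $r\in\hat R$, which gives (ii).

Let $k\in\ker\psi$ and $\tau\in E(R)$. Theorem \ref{known}(i), applied over the ring $R[\Ga]$, gives
\begin{equation}\label{generic}
{}^g\tau\cdot\tau^{-1}=\prod_jx_{\alpha_j}(p_j)\qquad\text{with }p_j\in R[\Ga].
\end{equation}
Specialising $g$ to $1$ shows that $\prod_jx_{\alpha_j}(p_j(1))=1$. Choose a net with $\phi(\sigma_i)\to k$. Then $f(\Ad\sigma_i)\to1$, and so
\[[k,\phi(\tau)]=\lim_i\prod_j\hat x_{\alpha_j}(f(p_j(\Ad\sigma_i)))=\prod_j\hat x_{\alpha_j}(f(p_j(1)))=1.\]
Conversely, if $k$ centralises $\phi(E(R))$, then $\psi(k)$ centralises $\Ea(K)$. By the last assertion of Lemma \ref{entries}, $\psi(k)=1$.
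\end{proof}

We turn to commensurated subgroups. Almost ideals were defined in the introduction.

\begin{lemma}\label{almost}
Let $A$ be an almost ideal, $A'\subseteq A$ a nonunital subring of finite index, and $q_1,\dots,q_n$ polynomials over $R$ without constant term. Then there is a nonunital subring $A''\subseteq A$ such that $[A:A'']$ and $[C(A):C(A'')]$ are finite and each $q_j$ takes values in $A'$ on arguments from $A''$.
\end{lemma}
\begin{proof}
Let $T$ consist of $1$ and the coefficients of the $q_j$. Put $B:=\Z1+A$ and $A'':=\{a\in A\mid aTB\subseteq A'\}$. This is an ideal of $B$, and it has the last property. Let $D$ consist of $1$ and a set of representatives for $A/A'$. Since $A'A'\subseteq A'$, we have $A''=\{a\in A\mid aTD\subseteq A'\}$. This is a finite intersection of subgroups of finite index in $A$. Finally, reduction of $\Ad\sigma$ modulo $A''$ is a homomorphism on $C(A)$ with finite image and kernel $C(A'')$.
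\end{proof}

\begin{theorem}\label{thmB}
A subgroup $H\leq G(R)$ is commensurated by $E(R)$ iff there is an almost ideal $A$ of $R$ satisfying the following conditions.
\begin{enumerate}[(i)]
\item $E(A)\leq H_0\leq C(A)$ for a subgroup $H_0$ of finite index in $H$.
\item For each $\tau\in E(R)$ there is a nonunital subring $A'$ of finite index in $A$ with ${}^\tau E(A')\leq H$.
\end{enumerate}
The group $H$ determines $A$ up to commensurability, and every almost ideal occurs.
\end{theorem}
\begin{proof}
$(\Rightarrow)$ The group $\Gamma:=\langle H,E(R)\rangle$ commensurates $H$. Let $\phi:\Gamma\to\LL$ be the Schlichting completion, so that $\LL$ is the closure of the image of $\Gamma$ in $\operatorname{Sym}(\Gamma/H)$. Then $\LL$ is locally compact and $H=\phi^{-1}(V)$ for a compact open subgroup $V$; see \cite[Section 3]{sw}. Apply Theorem \ref{thmA}.

Any compact open subgroup $O_1$ of $\hat R$ contains the compact open nonunital subring $\{r\in O_1\mid rO_1\subseteq O_1\}$. So we can choose a compact open nonunital subring $O\subseteq\bigcap_\alpha\hat x_\alpha^{-1}(V)$. Put $A:=f^{-1}(O)$. For $r\in R$, the subgroup $\{a\in O\mid f(r)a\in O\}$ is open and hence of finite index in $O$. Thus $A$ is an almost ideal, and $E(A)\leq H$. The subgroup $C(O)$ is open in $\Ga(\hat R)$, so $V\cap\psi^{-1}(C(O))$ has finite index in $V$. Its preimage in $\Gamma$ is $H_0:=H\cap C(A)$. This proves (i). For (ii), choose a compact open nonunital subring $O'\subseteq O$ with ${}^{\phi(\tau)}\hat x_\alpha(O')\leq V$ for all $\alpha$, and put $A':=f^{-1}(O')$.

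$(\Leftarrow)$ Let $\tau\in E(R)$. In \eqref{generic} write $p_j=p_j(1)+q_j$ and move the factors $x_{\alpha_j}(p_j(1))$, whose product is $1$, to the right. We obtain
\[[\sigma,\tau]=\prod_j{}^{\tau_j}x_{\alpha_j}(q_j(\Ad\sigma))\qquad\text{for all }\sigma\in G(R).\]
Here the $\tau_j\in E(R)$ do not depend on $\sigma$, and the $q_j$ are polynomials without constant term in the entries of $g-1$. By (ii) there is a single $A'$ with ${}^{\tau_j}E(A')\leq H$ for all $j$. Take $A''$ from Lemma \ref{almost}. Then $H\cap C(A'')$ has finite index in $H$ by (i). For $\sigma$ in this subgroup we have $[\sigma,\tau]\in H$, and hence ${}^\tau\sigma\in H$. As $\tau$ was arbitrary, $E(R)$ commensurates $H$.

Condition (i) implies $A=\{r\mid x_\alpha(r)\in H_0\}$, which has finite index in $\{r\mid x_\alpha(r)\in H\}$. Finally, for any almost ideal $A$, the group $H=C(A)$ satisfies (i), and it satisfies (ii) by Lemma \ref{almost}.
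\end{proof}

\begin{corollary}
Let $R$ be an algebra over $\RR$ or $\overline{\Q}$. If $H\leq G(R)$ is commensurated by $E(R)$, then a subgroup of finite index in $H$ is normalised by $E(R)$.
\end{corollary}
\begin{proof}
Let $k$ be the ground field and take $A$ from Theorem \ref{thmB}. The map $\lambda\mapsto[A:A\cap\lambda A]/[\lambda A:A\cap\lambda A]$ is a homomorphism $k^\times\to\Q_{>0}$. It is trivial on positive integers, since these have roots of all orders in $k$. So $A$ is divisible and has no proper subgroup of finite index. Hence $A$ is an ideal, and Condition (ii) gives $E(R,A)\leq H$. By Theorem \ref{known}(ii), $E(R)$ normalises $H\cap C(A)$.
\end{proof}

\begin{corollary}
Let $\LL$ be a nondiscrete, topologically simple, locally compact group. If there is a homomorphism $E(R)\to\LL$ with dense image, then $\LL\cong\Ea(k)$ as a topological group, for some local field $k$.
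\end{corollary}
\begin{proof}
Since $E(R)$ is perfect, $\LL$ is nonabelian. So $\psi$ is injective and $\hat R$ is nondiscrete. If $J$ is a proper closed ideal of $\hat R$, then $\psi^{-1}(C(J))$ is a proper closed normal subgroup containing $\hat x_\alpha(J)$. Hence $J=0$. In particular, $\hat R$ is a domain, and it is connected or totally disconnected.

Suppose $\hat R$ is connected. Its largest compact additive subgroup is a closed ideal, which is proper because compact rings with $1$ are totally disconnected. So $\hat R$ is a finite-dimensional real algebra, and hence a field. Suppose $\hat R$ is totally disconnected. Choose a compact open nonunital subring $O$ with $1\notin O$. It is profinite and has no nonzero idempotent, so its elements are topologically nilpotent. Thus $1+O$ consists of units, maximal ideals are closed, and $\hat R$ is again a field.

So $k:=\hat R$ is a local field. The group $\Ea(k)$ is closed in $\Ga(k)$ \cite[Section 6]{bt}, whence $\psi(\LL)=\Ea(k)$. Therefore $\LL$ is generated by the $\hat x_\alpha(k)$ and is $\sigma$-compact. By the open mapping theorem, $\psi$ is a homeomorphism onto its image.
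\end{proof}

\begin{remark}
Normality can be iterated at the cost of replacing $I$ by a power of $I$ on the left of \eqref{e1}, as in \cite{wilson,preusser}. Commensuration cannot be iterated. Let $p\geq5$, $I=\bigoplus_{\mathbb N}\F_p$ and $R=\F_p+I\subseteq\prod_{\mathbb N}\F_p$. All conjugacy classes of $E(R,I)$ are finite, so $E(R,I)$ commensurates each of its subgroups. Thus $H=x_\alpha(I)$ is commensurated in a normal subgroup of $E(R)$. But $E(A)\leq H$ forces $A=0$, while $H$ is infinite and $H\cap C(0)$ is trivial.
\end{remark}

\end{document}
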